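\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{NB}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}\newcommand{\bS}{\mathbb S}
\newcommand{\Cl}{\mathrm{Cl}}\newcommand{\SU}{\mathrm{SU}}\newcommand{\G}{\mathrm{G}_2}
\newcommand{\Spin}{\mathrm{Spin}}\newcommand{\GL}{\mathrm{GL}}\newcommand{\Id}{\mathrm{Id}}
\newcommand{\cA}{\mathcal A}\newcommand{\cJ}{\mathcal J}\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}\newcommand{\cH}{\mathcal H}\newcommand{\cF}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}\DeclareMathOperator{\pr}{pr}

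\begin{document}
\title[Flexibility of harmonic spinors]{Flexibility of harmonic spinors on $\SU(3)$- and $\G$-manifolds and in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the $\SU(3)$- and $\G$-structures defined by a harmonic spinor are $C^0$-dense on every closed spin manifold of dimension $6$ or $7$. In any dimension $n\geq3$, every unit spinor can be deformed, together with the metric, into a harmonic one. The method also shows that a finite part of the Dirac spectrum can be prescribed with multiplicities, subject only to the known constraints, as conjectured by Dahl.
\end{abstract}
\maketitle

\section{Introduction}

The subject of this paper is the existence of solutions $(g,\phi)$ to
\begin{equation}\label{eq:main}
D^g\phi=0,\qquad |\phi|=1
\end{equation}
on a closed spin manifold $M^n$, where $D^g$ is the Riemannian Dirac operator. Agricola, Chiossi, Friedrich and H\"oll \cite[Theorems 3.7, 4.6]{ACFH} showed that the real solutions are the $\SU(3)$-structures of class $\chi_{2\bar2345}$ with $\delta\omega=-2\eta$ if $n=6$, and the $\G$-structures of class $\mathcal W_{23}$ if $n=7$. The chiral real solutions for $n=8$ are the balanced $\Spin(7)$-structures, see \cite{Iv,BMM}. These characterisations do not say which manifolds carry a solution. Nilmanifold examples are given in \cite{ACFH,BMM}. The closest general statement we know is the $h$-principle for cocalibrated $\G$-structures \cite{CN}, which gives $D^g\phi=f\phi$ for some function $f$.

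We prove that there is no obstruction. \emph{Every $\SU(3)$-, $\G$- or $\Spin(7)$-structure on a closed manifold is a uniform limit of structures solving \eqref{eq:main}} (Corollary \ref{cor:G}). More generally, by Theorem \ref{thm:unit}, every closed spin manifold of dimension $n\geq3$ carries a solution, and every homotopy class of unit sections of an irreducible real spinor bundle contains one. Uniform approximation is always possible precisely when $n\equiv0,4,6,7\bmod 8$.

Even without the condition $|\phi|=1$, existence for all $n\geq 3$ is a conjecture of B\"ar and Dahl \cite{BD}. It was proved for $n\equiv0,1,7\bmod8$ in \cite{Hi}, for $n\equiv3\bmod4$ in \cite{Ba}, and for $n\geq6$ in \cite{CSS}. The cases $n=4,5$ are listed as open in \cite{Lo}, although the earlier preprint \cite{Fa} claims them. B\"ar and Dahl also suggested that $\dim\ker D^g$ may be unbounded on every such manifold. Dahl \cite{Da} conjectured that any finite part of the spectrum can be prescribed, up to the constraints imposed by the spin representation and the index theorem, and he proved this for simple non-zero eigenvalues. The smallest kernel allowed by the index theorem is attained \cite{Ma,ADH}, and a multiple eigenvalue can be produced if $n\equiv0,6,7\bmod8$ \cite{No}. Theorem \ref{thm:spec} proves Dahl's conjecture in full. In particular, it determines all values of $\dim\ker D^g$.
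\bigbreak

Section \ref{sec:alg} contains the Clifford algebra we need. In section \ref{sec:pot} we show that $D^g+A$ is a limit of Riemannian Dirac operators for every odd symmetric Clifford potential $A$. The metrics are corrugated in the manner of Nash and Kuiper; the second-order effect that we exploit appears, on the flat $3$-torus, in \cite{DLV}. Section \ref{sec:unit} treats unit spinors, with the help of Gromov's convex integration. Section \ref{sec:spec} treats the spectrum. There we use the idea of stable multiplicities from \cite{CdV}, and a degree argument that extends the one in \cite{Da}.

\section{Clifford linear algebra}\label{sec:alg}

Throughout, $n\geq3$. Let $\Cl=\Cl^0\oplus\Cl^1$ be the real Clifford algebra of $\R^n$, with $e_i^2=-1$ and the anti-involution given by $e_i^*=-e_i$. Its odd symmetric elements form the space
\[
\cA=\Lambda^3\oplus\Lambda^7\oplus\Lambda^{11}\oplus\cdots .
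\]
A \emph{module} $W=W^0\oplus W^1$ is real and orthogonally graded, and vectors act on it by skew-symmetric maps. Let $\cJ$ be the space of odd skew-symmetric endomorphisms of $W$ commuting with $\Cl$, and $J_1,\dots,J_r$ a basis of it.

\begin{dfn}
The \emph{currents} of $\phi\in W^0$ are the vectors $V_a=V_a(\phi)$ defined by
\[
g(V_a,X)=(X\phi,J_a\phi),\qquad a=1,\dots,r.
\]
We call $\phi$ \emph{cyclic} if $\Cl\,\phi=W$. We call it \emph{regular} if the map $\GL^+(n)\times W^0\to(\R^n)^r$, $(b,\psi)\mapsto(bV_a(\psi))_a$, is a submersion at $(\Id,\phi)$, and hence at all $(b,\phi)$.
\end{dfn}

A spinor with linearly independent currents is regular.

\begin{lem}\label{lem:split}
For every $\phi\in W^0$ we have $\cA\phi\perp\cJ\phi$. If $\phi$ is cyclic, then $J\mapsto J\phi$ is injective and $W^1=\cA\phi\oplus\cJ\phi$.
\end{lem}
\begin{proof}
Orthogonality holds because $JA$ is skew for $J\in\cJ$, $A\in\cA$, and injectivity is clear. Let $\zeta\in W^1$ be orthogonal to $\cA\phi$. For $a,c\in\Cl$ the odd part of $a^*c+c^*a$ lies in $\cA$, so
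\[
(a\phi,c\zeta)+(c\phi,a\zeta)=0 .
\]
As $\phi$ is cyclic, $a\phi=0$ implies $a\zeta=0$. Thus $J(a\phi):=a\zeta$ defines an element of $\cJ$ with $J\phi=\zeta$.
\end{proof}

Suppose $W$ is irreducible. Then $W^0$ is an irreducible real spin representation, and all its non-zero elements are cyclic. The classification of Clifford modules \cite{ABS,LM} gives
\begin{center}
\begin{tabular}{c||c|c|c|c|c|c|c|c}
$n\bmod 8$&0&1&2&3&4&5&6&7\\ \hline
$r$&0&1&2&3&0&1&0&0
\end{tabular}
\end{center}
\medskip
and we may take the $J_a$ to be anticommuting complex structures. For orthonormal vectors $f_1,\dots,f_r$, the maps $f_aJ_a$ are commuting symmetric involutions of $W^0$. If $X\perp f_a$, then $XJ_a$ anticommutes with $f_aJ_a$. Hence a common unit eigenvector has currents $V_a=\pm f_a$. It follows that the spinors with independent currents are open and dense in $W^0$. For $n=3$ all non-zero spinors have this property, by transitivity.

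For $n=10$ we need a classical description, cf.\ \cite{Ig}. Here $J_1J_2$ is a complex structure and $W^0=\Lambda^0\C^5\oplus\Lambda^2\C^5\oplus\Lambda^4\C^5$. Up to conjugation and a constant factor, $V_1+iV_2$ is the unique equivariant quadratic map
\begin{equation}\label{eq:ten}
q(\phi)=\big(\phi_0\phi_4-\tfrac12\phi_2\wedge\phi_2,\ \phi_4\lrcorner\,\phi_2\big)\in\Lambda^4\C^5\oplus\C^5=\C^{10}.
\end{equation}
Both summands are isotropic, and $q(\phi)$ is a null vector. So the currents are independent unless $q(\phi)=0$. The non-zero solutions of $q=0$ are the pure spinors, which form a single orbit of $\R_+\times\Spin(10)$, of real codimension $10$.

\begin{lem}\label{lem:reg}
If $W$ is irreducible and $n\neq10$, the non-regular spinors in $W^0\setminus\{0\}$ form a semialgebraic set of codimension greater than $n$.
\end{lem}
\begin{proof}
Differentiation shows that $\phi$ is non-regular if and only if there is a unit tensor $\xi=\sum\xi_a\otimes J_a\in\R^n\otimes\cJ$ with
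\[
\textstyle\sum\xi_aJ_a\phi=0,\qquad\sum\xi_a\otimes V_a(\phi)=0 .
\]
No $\phi\neq0$ satisfies this when $r\leq1$ or $n=3$. So let $r\in\{2,3\}$, $n\geq11$ and $d=\dim W^0$. After an orthogonal change of basis in $\cJ$ we have $\xi_a=s_af_a$, with the $f_a$ orthonormal. Let $f_0$ be a unit vector orthogonal to all $f_a$. Then $f_0f_a$ reverses the sign of $f_aJ_a$ and commutes with the other involutions, so all common eigenspaces have dimension $d/2^r$.

If only one $s_a$ is non-zero, $\sum s_af_aJ_a$ is invertible. If three are non-zero, its kernel has dimension at most $d/4$, and $\xi$ depends on $3n-1$ parameters. If exactly two are non-zero, a kernel requires them to have equal modulus. Such $\xi$ depend on at most $2n-1$ parameters. The kernel then has dimension $d/2$, and the second equation cuts out a proper subvariety of it, because common eigenvectors have non-zero currents. Altogether the non-regular set has dimension at most
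\[
\max\{d/4+3n-1,\ d/2+2n-2\}.
\]
This is less than $d-n$, since $d=64$ for $n=11$ and $d\geq2^{n/2}$ for $n\geq18$.
\end{proof}

\section{Dirac operators with potential}\label{sec:pot}

Let $(M^n,g)$ be a connected Riemannian spin manifold, closed unless stated otherwise, and let $\Sigma=\Sigma^0\oplus\Sigma^1$ be the bundle associated with a module $W$. Any $\Cl^0$-linear embedding of $W^0$ in the usual real or complex spinor module extends to a $\Cl$-linear map on $W$ that is injective on $W^1$. Therefore harmonic sections of $\Sigma^0$ are harmonic spinors in the usual sense.

\subsection{Frame changes}
A \emph{frame change} is a section $b$ of $\GL^+(TM)$ homotopic to $\Id$. For a local orthonormal frame $e_i$, the fields $E_i=be_i$ are orthonormal for a metric $g_b$, whose volume form we write as $\rho\,\mathrm{vol}_g$. As in \cite{BG}, $b$ identifies the spinor bundles of the two metrics. The operator $D_b:=\rho^{1/2}D^{g_b}\rho^{-1/2}$ on $\Sigma$ is unitarily equivalent to $D^{g_b}$. The local formula for the spin connection gives
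\begin{equation}\label{eq:Db}
D_b=\sum_ie_i\big(E_i+\tfrac12\dv E_i\big)+\frac18\sum_{i,j,k\text{ distinct}}c_{ijk}\,e_ie_je_k,
\qquad[E_i,E_j]=\sum_kc_{ijk}E_k,
\end{equation}
where $\dv$ refers to $g$. Together with Lemma \ref{lem:split} this implies
\begin{equation}\label{eq:div}
(D_b\phi,J_a\phi)=\tfrac12\dv\big(bV_a(\phi)\big),\qquad\phi\in\Gamma(\Sigma^0).
\end{equation}

A \emph{potential} is a smooth section $A$ of the bundle with fibre $\cA$. The operator $D_b+A$ is elliptic, symmetric and odd. It commutes with all $\Cl$-linear endomorphisms of $W$, and it has the unique continuation property.

\subsection{Approximation}
We measure a first-order operator $\sum a_i\nabla_{e_i}+a_0$ by the supremum norm $\|\cdot\|$ of its coefficients. This controls its norm as a map $W^{1,p}\to L^p$.

\begin{thm}\label{thm:approx}
Let $b_t$ and $A_t$ be frame changes and potentials depending smoothly on $t$ in a closed ball, and let $\eps>0$. There are smooth families of frame changes $b'_t$ and of invertible sections $U_t$ of $\Cl^0(TM)$ such that, for all $t$,
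\[
|b'_t-b_t|<\eps,\qquad|U_t-1|<\eps,\qquad\big\|U_t^*D_{b'_t}U_t-(D_{b_t}+A_t)\big\|<\eps .
\]
\end{thm}
\begin{proof}
All choices below are smooth in $t$ and all estimates are uniform, so we omit $t$. Using a partition of unity and the Gram--Schmidt process, write the part of $A$ of top degree $p$ as a finite sum of terms
\[
C=\lambda\,\xi v_2\cdots v_p,\qquad\xi=b^*du=\textstyle\sum E_i(u)e_i .
\]
Here $u$ is a coordinate function on a chart, $\lambda$ has compact support in the chart, and the $v_i$ are orthonormal and orthogonal to $\xi$. Fix a cut-off function $\chi$ in the chart with $\chi\lambda=\lambda$. For large $N$ put $s=N^{-1/2}$ and $\vartheta=Nu$, and denote $\partial_\vartheta$ by a dot. In any matrix algebra, $H=H_1\cos\vartheta+H_2\sin\vartheta$ satisfies $[H,\dot H]=[H_1,H_2]$, whence
\begin{equation}\label{eq:exp}
N\,(e^{sH})^{\textstyle\cdot}\,e^{-sH}=Ns\dot H+\tfrac12[H_1,H_2]+O(s).
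\end{equation}

Suppose first that $p\geq7$. Then $C=A_1\xi^{-1}A_2$ for the potentials $A_1=|\xi|^2\lambda v_2v_3v_4$ and $A_2=\chi v_5\cdots v_p$. Put $H_i=\xi^{-1}A_i$ and $U=e^{sH}$. Then $\xi\dot H$ is a potential of degree less than $p$, and
\[
\xi[H_1,H_2]=A_1\xi^{-1}A_2-A_2\xi^{-1}A_1=C+C^*=2C .
\]
Since $\sum e_iE_i(U)=N\xi\dot U+O(s)$, formula \eqref{eq:exp} yields
\[
U^*\big(D_b+A-C-Ns\,\xi\dot H\big)U=D_b+A+O(s),
\]
the terms of order $Ns$ cancelling exactly. Thus $C$ can be traded for terms of lower degree. Such steps can be composed, because conjugation by a fixed smooth $U$ is continuous for $\|\cdot\|$. After finitely many of them we may assume that $A$ is a $3$-form.

Now let $C=\lambda\xi v_2v_3$. Consider the symmetric endomorphisms of $TM$
\[
H_1=2\lambda(v_2\otimes v_2-v_3\otimes v_3),\qquad H_2=\chi(v_2\otimes v_3+v_3\otimes v_2),
\]
and put $m=e^{sH}$, $b'=bm$. As $m\xi=\xi$, the new frame $E_i'=\sum m_{ij}E_j$ satisfies $E'_i(u)=\xi_i$ and $\dv E_i'=\dv E_i+O(s)$. With $\mu=N\dot mm^{-1}$, its structure functions are
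\[
c'_{ijk}=c_{ijk}+\xi_i\mu_{jk}-\xi_j\mu_{ik}+O(s).
\]
Only the skew part of $\mu$ contributes to \eqref{eq:Db}. By \eqref{eq:exp} it equals $2\lambda(v_2\otimes v_3-v_3\otimes v_2)+O(s)$. Hence
\[
D_{b'}=D_b+\frac14\sum_{i,j,k\text{ distinct}}\xi_i\mu_{jk}\,e_ie_je_k+O(s)=D_b+C+O(s).
\]
Each remaining term of $A$ has the form $b^*\tau$, for a decomposable coordinate $3$-form $\tau$. Replacing it by $b'^*\tau$ costs $O(s)$. We may therefore repeat the construction with $b'$ in place of $b$, and absorb the terms one at a time.
\end{proof}

\section{Harmonic unit spinors}\label{sec:unit}

By \eqref{eq:div}, the currents of a harmonic spinor are divergence-free. We show that this is essentially the only obstacle to approximation, and then remove it by a homotopy.

\subsection{Approximation by harmonic spinors}

\begin{lem}\label{lem:coker}
Let $M$ be possibly non-compact, and let $P=D_b+A$ annihilate $\phi\in\Gamma(\Sigma^0)$ and $\zeta\in\Gamma(\Sigma^1)$. Assume that at some point $\phi$ is cyclic with independent currents. If $\int(\dot P\phi,\zeta)=0$ for all compactly supported variations of $(b,A)$, then $\zeta=J\phi$ for a constant $J\in\cJ$.
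\end{lem}
\begin{proof}
The assumption on $\phi$ holds on a connected open set $O$. Varying $A$ and using Lemma \ref{lem:split}, we find $\zeta=\sum q_aJ_a\phi$ on $O$, for smooth functions $q_a$. Varying $b$ in $O$ and using \eqref{eq:div}, we obtain
\[
0=\textstyle\sum\int q_a\dv(\dot bV_a)=-\sum\int dq_a(\dot bV_a).
\]
As the $V_a$ are independent, the $q_a$ are constant. Unique continuation, applied to $\zeta-\sum q_aJ_a\phi$, finishes the proof.
\end{proof}

\begin{prop}\label{prop:exact}
Let $\phi\in\Gamma(\Sigma^0)$ be cyclic outside a finite, possibly empty, set near which $D_b\phi=0$. Suppose that $\dv(bV_a(\phi))=0$ for all $a$, and that the currents are independent at some point. Then $(b,\phi)$ is a uniform limit of smooth pairs $(b',\phi')$ with $D_{b'}\phi'=0$.
\end{prop}
\begin{proof}
Where $\phi$ is cyclic, \eqref{eq:div} and Lemma \ref{lem:split} show that $D_b\phi$ lies in the subbundle $\cA\phi$. The solution $A$ of $A\phi=-D_b\phi$ with least pointwise norm is therefore a smooth potential. Let $K^0\oplus K^1$ be the kernel of $P=D_b+A$, and let $C$ be the $L^2$-orthogonal complement of $\cJ\phi$ in $K^1$. By Lemma \ref{lem:coker} the map $\dot P\mapsto\pr_C(\dot P\phi)$ is onto $C$. So there is a smooth family $P_t=D_{b_t}+A_t$, for small $t\in C$, with $P_0=P$ and $\pr_C(P_t\phi)=t+O(|t|^2)$.

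Fix $p>n$. Since $P$ maps $(K^0)^\perp$ isomorphically onto $(K^1)^\perp$, every $Q\colon W^{1,p}(\Sigma^0)\to L^p(\Sigma^1)$ close to $P$ determines a unique
\[
\psi(Q)\in\phi+(K^0)^\perp\quad\text{with}\quad Q\psi(Q)\in K^1,
\]
and $\psi(Q)$ depends smoothly on $Q$. The map $F(Q)=\pr_CQ\psi(Q)$ satisfies $F(P_t)=t+O(|t|^2)$. Choose a small $\delta>0$. Then use Theorem \ref{thm:approx} to choose $Q_t=U_t^*D_{b_t'}U_t$ so close to $P_t$ that $|F(Q_t)-t|<\delta$ for $|t|\leq\delta$. By Brouwer's theorem, $F(Q_t)=0$ for some $t$.

For this $t$ the spinor $\psi=\psi(Q_t)$ solves $Q_t\psi=J\phi$ for some $J\in\cJ$. The operator $JQ_t$ is skew-symmetric, so
\[
0=\textstyle\int(Q_t\psi,J\psi)=\int(J\phi,J\psi).
\]
As $\psi$ is close to $\phi$ and $J\mapsto J\phi$ is injective, this forces $J=0$. Hence $\phi'=U_t\psi$ lies in the kernel of $D_{b_t'}$, and in particular it is smooth. It is uniformly close to $\phi$ because $W^{1,p}\subset C^0$.
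\end{proof}

\subsection{Conserved currents}
We recall Gromov's theorem \cite[Theorem 18.4.1]{EM}. A \emph{principal subspace} consists of all $1$-jets at a point with a given value and a given derivative along a hyperplane. An open first-order relation is \emph{ample} if each path component of its intersection with a principal subspace has that subspace as convex hull. For an ample relation, a formal solution that is genuine near a closed set can be deformed to a genuine solution, through formal solutions and without change near that set.

\begin{lem}\label{lem:curr}
Let $\phi\in\Gamma(\Sigma^0)$ be regular outside a finite set $Z$. Suppose that near each $z\in Z$ its currents are divergence-free, and independent except possibly at $z$. Then there are a frame change $b$ and a spinor $\phi'$, as $C^0$-close to $\phi$ as desired, such that $\dv(bV_a(\phi'))=0$ for all $a$, and $(b,\phi')=(\Id,\phi)$ near $Z$.
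\end{lem}
\begin{proof}
Near $z\in Z$, each $V_a$ is the divergence of a bivector field. Cutting off these bivector fields gives divergence-free fields $X_a$, supported in small balls around $Z$ and equal to $V_a$ near $Z$. By independence, $X_a=BV_a$ for an endomorphism field $B$ with $B=\Id$ near $Z$. If $Z$ is empty, take $B=0$.

Fix an embedding $\iota\colon M\to\R^m$. For a section $\beta(x,\vartheta)$ of $\Lambda^2TM\otimes T^*M$ over $M\times T^m$, let $\partial\beta=\sum_j e_j\lrcorner\,\partial_j\beta\in\mathrm{End}(TM)$. Here $\partial_j$ is the derivative along the torus $T^m$ in the direction $d\iota(e_j)$. Consider the open relation
\[
\det(B+\partial\beta)>0 .
\]
On a principal subspace, either $B+\partial\beta$ is constant, or it ranges over all endomorphisms with a given composition with some covector. In the second case one row of the matrix is fixed and the others are free. The relation is then either empty or the product of a vector space with a component of $\GL(n-1)$. Such a component has full convex hull since $n-1\geq2$. So the relation is ample.

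There is a formal solution with $B+\partial\beta=\Id$ that vanishes near $Z\times T^m$. Gromov's theorem provides a section $\beta$, vanishing near $Z\times T^m$, such that $\hat b=B+\partial\beta$ is invertible and homotopic to $\Id$. Put $b_N(x)=\hat b(x,N\iota(x))$. The vector fields
\[
X_a^N=BV_a+\dv\big(N^{-1}\beta(x,N\iota(x))V_a\big)=b_NV_a+O(N^{-1})
\]
are divergence-free, and the error term vanishes on a fixed neighbourhood of $Z$. Outside this neighbourhood, the pairs $(b_N(x),\phi(x))$ stay in a compact set independent of $N$, along which $(b,\psi)\mapsto(bV_a(\psi))_a$ is a submersion. The implicit function theorem now gives a smooth pair $(b,\phi')=(b_N,\phi)+O(N^{-1})$ with $bV_a(\phi')=X_a^N$, unchanged where the error vanishes.
\end{proof}

\subsection{Existence}

\begin{thm}\label{thm:unit}
Let $M^n$ be a closed connected spin manifold, $n\geq3$.
\begin{enumerate}
\item Let $\phi$ be a unit section of the bundle associated with an irreducible real spin representation, for a metric $g$. Then $(g,\phi)$ is homotopic, through such pairs, to a solution of \eqref{eq:main}.
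\item If $n\equiv0,4,6,7\bmod8$, every such pair is a uniform limit of solutions. In the other dimensions there are pairs on $M$ that are not.
\item In every case, $M$ admits a metric with a harmonic spinor of length one.
\end{enumerate}
\end{thm}
\begin{proof}
Suppose $D_b\psi=0$ and $\psi$ has no zeros. Then $\tilde\psi=\rho^{-1/2}\psi$ is harmonic for $g_b$. By conformal covariance, $\tilde\psi/|\tilde\psi|$ is harmonic for $|\tilde\psi|^{4/(n-1)}g_b$. This normalisation preserves homotopy classes, and it preserves uniform convergence to a pair with $|\phi|=1$. So it suffices to find harmonic spinors without zeros.

(2) If $r=0$, Proposition \ref{prop:exact} applies directly. If $r>0$, the equation $\dv V_1=0$ passes to uniform limits in the sense of distributions. Unit sections with $V_1\not\equiv0$ exist because $\dim W^0>n$. A conformal change of $g$ that keeps $\phi$ fixed then makes $\dv V_1\neq0$.

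(1) Perturb $\phi$ so that its currents are independent at some point. If $n\neq10$, Lemma \ref{lem:reg} and transversality allow us to assume that $\phi$ is everywhere regular. Now apply Lemma \ref{lem:curr} with $Z=\emptyset$, followed by Proposition \ref{prop:exact}.

If $n=10$, we may assume that $\phi$ meets the pure spinors transversally, over a finite set $Z$. Near $z\in Z$ make $g$ flat, with coordinates $x$ centred at $z$ and a frame in which $\phi(z)=1\in\Lambda^0\C^5$. Near $1$ the pure spinors form the graph $\phi_4=\phi_2\wedge\phi_2/2\phi_0$. Without creating new pure values, we can therefore deform $\phi$ near $z$ to $1+Lx$, where $L\colon\R^{10}\to\Lambda^4\C^5$ is a real isomorphism. We can also move $L$ freely in its component of the space of isomorphisms.

Identify the isotropic space $\Lambda^4\C^5\subset\C^{10}$ with $\R^{10}$ by taking real parts. By \eqref{eq:ten} the currents are constant combinations of $Lx$ and $ILx$, for an orthogonal complex structure $I$. They are divergence-free when $L$ is symmetric and trace-free, and both components of $\GL(10)$ contain such matrices. So Lemma \ref{lem:curr} and Proposition \ref{prop:exact} apply again.

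(3) For $n\neq4,8$ the irreducible representations have dimension greater than $n$. Unit sections then exist and (1) applies. For $n=4,8$ take $W=W_+\oplus W_-$, the sum of the two irreducible modules. Then $W^0$ is the real spinor module, and $\dim W^0_\pm=n$. Choose $\phi=\phi^++\phi^-$ such that $\phi^+$ and $\phi^-$ have transversal zeros and no common zero. Let $Z$ be the union of their zero sets.

Outside $Z$ the spinor $\phi$ is cyclic, and its currents are independent. Indeed, $r=0$ for $W_\pm$, so any $J\in\cJ\setminus\{0\}$ exchanges $W_+$ and $W_-$, and is invertible. Then $(X\phi,J\phi)=2(X\phi^-,J\phi^+)$ is non-zero for some $X$, because $\R^n\phi^-=W_-^1$.

Near a zero of $\phi^+$ we arrange, as before, that $g$ is flat, $\phi^-$ is constant, and $\phi^+=(Lx)\phi^-$ in the real spinor module, with $L$ invertible, symmetric and trace-free. We treat the zeros of $\phi^-$ in the same way. Then $D^g\phi=0$ near $Z$. Lemma \ref{lem:curr} and Proposition \ref{prop:exact} give a harmonic spinor uniformly close to $\phi$, hence without zeros.
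\end{proof}

Combining part (2) with the characterisations quoted in the introduction gives the following.

\begin{cor}\label{cor:G}
On a closed manifold, the following structures are $C^0$-dense among all structures with the same group, and so occur in every homotopy class:
\begin{enumerate}
\item $\SU(3)$-structures of class $\chi_{2\bar2345}$ with $\delta\omega=-2\eta$, in dimension $6$;
\item $\G$-structures of class $\mathcal W_{23}$, in dimension $7$;
\item balanced $\Spin(7)$-structures, in dimension $8$.
\end{enumerate}
In particular, the structures in $(1)$ and $(2)$ exist on every closed spin manifold of the respective dimension.
\end{cor}

\begin{NB}
The topology cannot be strengthened to $C^1$, since \eqref{eq:main} is a first-order equation. We make no claim about the pure subclasses $\mathcal W_2$ and $\mathcal W_3$.
\end{NB}

\section{The Dirac spectrum}\label{sec:spec}

We now take $W=\Cl$, so that kernels are graded right $\Cl$-modules. Let $\cH(\cK)$ be the space of odd symmetric $\Cl$-linear endomorphisms of such a module $\cK$. We call $\cK$ \emph{rigid} if $\cH(\cK)=0$. The plan is to cut $M$ along a torus, make the kernel rigid on one side and zero on the other, and insert a cylinder with a large and fully adjustable kernel.

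\subsection{Potentials on a cylinder}
Embed $D^2\times T^{n-2}$ in a ball in $M$, and let $\T=\R^{n-1}/\Gamma$ be its boundary. Spinors on $\T$ are antiperiodic along the meridian $\gamma_1$. Complete $\gamma_1$ to a basis $\gamma_i$ of $\Gamma$. After adding $\gamma_1$ where necessary, spinors are periodic along $\gamma_i$ for $i\geq2$. The \emph{frequencies} of spinors on $\T$ are then the $\xi$ with
\[
\xi\cdot\gamma_1\in\pi+2\pi\Z,\qquad\xi\cdot\gamma_i\in2\pi\Z\quad(i\geq2).
\]
Zero is not a frequency. Hence $D+A$ is Fredholm on any manifold with ends $\T\times[0,\infty)$, provided $A$ has compact support.

Let $\Pi$ be the plane $\{\xi:\xi\cdot\gamma_i=0\text{ for }i\geq3\}$. Give $\T$ a generic flat metric, so that two frequencies in $\Pi$ have the same length only if they are equal or opposite. Let $e_1,e_2$ be an orthonormal basis of $\Pi$, and let $e_n=\partial_y$ on $Y=\T\times\R$.

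The Dirac equation on $Y$ will reduce to the Zakharov--Shabat system \cite{ZS}, in the following angular form. For $f\in C_c^\infty(\R)$ and $s>0$, let $\theta_s$ solve
\begin{equation}\label{eq:theta}
\theta'=f-s\sin2\theta,\qquad\theta=0\ \text{ for }y\ll0 .
\end{equation}
We call $s$ \emph{critical} for $f$ if $\theta_s\in\frac\pi2+\pi\Z$ for $y\gg0$.

\begin{lem}\label{lem:ode}
Let $\mathcal N\subset(0,\infty)$ meet bounded sets in finite sets, and let $s_1,\dots,s_k\in\mathcal N$ be distinct. There is an $f$ whose critical values in $\mathcal N$ are exactly $s_1,\dots,s_k$.
\end{lem}
\begin{proof}
We first construct a well with a single critical value $\kappa$. Let $\theta_\kappa$ increase smoothly from $0$, for $y\leq0$, to $\pi/2$, for $y\geq1/\kappa$. Put $f=\theta_\kappa'+\kappa\sin2\theta_\kappa\geq0$. The difference $d=\theta_s-\theta_\kappa$ solves a linear equation with source $(\kappa-s)\sin2\theta_\kappa$, so $d(1/\kappa)$ has the sign of $\kappa-s$. If $s<\kappa$, then $|d'|<2\kappa$, and so $0<d(1/\kappa)<\pi$. If $s>\kappa$, then $\theta_s\geq0$, and so $-\pi/2\leq d(1/\kappa)<0$. Hence only $\kappa$ is critical. Replacing $f$ by $(1+t)f$ moves $\theta_\kappa(1/\kappa)$ above or below $\pi/2$, according to the sign of $t$.

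Let $f_a$ be such a well for $s_a$, and consider
\[
f(y)=\textstyle\sum_a(1+t_a)f_a(y-aL),\qquad|t_a|\leq\delta,
\]
with $L$ large. No $s>\sup|f|$ is critical, since then $|\theta_s|<\pi/4$. So only a fixed finite subset of $\mathcal N$ matters. For small $\delta$, an element $s$ of this subset is critical for $(1+t_a)f_a$ only if $s=s_a$ and $t_a=0$.

Between the wells, $\pi\Z$ attracts every angle outside $\frac\pi2+\pi\Z$. Thus an angle that enters a non-critical well close to $\pi\Z$ is again close to $\pi\Z$ a distance $L$ later. The multiple of $\pi$ that it gains is locally constant in $t_a$. It follows that no $s\in\mathcal N$ other than the $s_a$ is critical for $f$. It also follows that, for some integer $m_a$, the angle $\theta_{s_a}((k+1)L)$ is close to $m_a\pi$ on the face $t_a=-\delta$ and close to $(m_a+1)\pi$ on the face $t_a=\delta$. By the Poincar\'e--Miranda theorem there is a $t$ at which it equals $(m_a+\frac12)\pi$ for all $a$.
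\end{proof}

\begin{prop}\label{prop:model}
For each $k$ there is a compactly supported potential $A$ on $Y$ such that the $L^2$-kernel $\cK_Y$ of $D+A$ is isomorphic to $\Cl^{\oplus k}$, and every element of $\cH(\cK_Y)$ is the compression to $\cK_Y$ of a compactly supported potential.
\end{prop}
\begin{proof}
Choose pairwise non-parallel frequencies $\xi_1,\dots,\xi_k\in\Pi$ whose lengths satisfy $s_{a+1}>2s_a$. The sums $s_a+s_b$, $a\leq b$, are then distinct. Take $f$ from Lemma \ref{lem:ode}, where $\mathcal N$ is the set of lengths of frequencies in $\Pi$, and put $A=f(y)e_1e_2e_n$. On the Fourier mode $e^{i\xi\cdot x}\psi(y)$, the equation $(D+A)\psi=0$ reads
\[
\psi'=(S_\xi-fI)\psi,\qquad S_\xi=ie_n\xi,\quad I=e_1e_2 .
\]
Here $S_\xi$ is Hermitian and $S_\xi^2=|\xi|^2$. Let $\xi''$ be the component of $\xi$ orthogonal to $\Pi$. Then $S_{\xi''}$ anticommutes with $S_{\xi-\xi''}$ and commutes with $I$, so
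\[
(S_{\xi''}\psi,\psi)'=2|\xi''|^2|\psi|^2 .
\]
This excludes $L^2$-solutions when $\xi''\neq0$.

For $\xi\in\Pi$ of length $s$, the operators $S_\xi$ and $I$ anticommute. The solutions that decay at $-\infty$ are $\varrho_s\,e^{-\theta_sI}v$, where $S_\xi v=sv$, $\theta_s$ solves \eqref{eq:theta}, and $\varrho_s'=s\varrho_s\cos2\theta_s$. They decay at $+\infty$ exactly when $s$ is critical. Combining the modes $\pm\xi_a$, we obtain $\cK_Y=\bigoplus_aF_a\Cl$, with
\[
F_a=\varrho_{s_a}e^{-\theta_{s_a}I}e^{u_aN_a},\qquad u_a=\xi_a\cdot x,\qquad N_a=s_a^{-1}\xi_ae_n .
\]
We normalise $\varrho_{s_a}$ so that $\int F_a^*F_b=\delta_{ab}$.

Elements of $\cH(\cK_Y)$ are matrices with entries $B_{ab}=B_{ba}^*\in\Cl^1$, and a potential $A'$ compresses to the matrix $(\int F_a^*A'F_b)$. Suppose that $(B_{ab})$ is orthogonal to all compressions. Then the potential $\sum F_aB_{ab}F_b^*$ vanishes identically. For $y\ll0$, $F_a$ is a positive multiple of $e^{s_ay}e^{u_aN_a}$, so we can separate the terms by their growth rates $s_a+s_b$. This gives $B_{aa}=0$, and shows that $e^{u_aN_a}B_{ab}\,e^{-u_bN_b}$ is skew for $a\neq b$.

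The angles $u_a,u_b$ vary independently. Hence, writing $B=B_{ab}$, the four elements $B$, $N_aB$, $BN_b$ and $N_aBN_b$ are skew. The first three conditions make $B$ anticommute with $N_a$ and $N_b$. The fourth then gives $[N_a,N_b]B=0$. But $[N_a,N_b]$ is a non-zero multiple of $e_1e_2$, so $B=0$.
\end{proof}

\subsection{The complement}
Let $X$ be the complement of the solid torus in $M$, completed by the end $\T\times[0,\infty)$. It is connected. The next lemma is an analogue of the minimality theorems of \cite{Ma,ADH}.

\begin{lem}\label{lem:rigid}
There are a metric on $X$, cylindrical at infinity, and a compactly supported potential for which the $L^2$-kernel $\cK_0$ of $D+A$ is rigid.
\end{lem}
\begin{proof}
Let $W\subset\Cl$ be an irreducible graded left ideal. Among pairs $(b,A)$ that are trivial outside a compact set, choose one that minimises the dimension of the kernel $K=\cK_0W$ of $P=D_b+A$ on $W$-valued spinors. Any $R\in\cH(\cK_0)$ preserves $K$ and commutes with $\cJ$. It is determined by its restriction to $K$, because $W\Cl=\Cl$. If $K^0=0$ we are done. Otherwise take $\phi\in K^0$ and a point $x$ with $\phi(x)\neq0$.

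By minimality, the kernels form a smooth vector bundle over every small finite-dimensional family through $P$. Consequently $\dot P\phi\perp K^1$ for all variations. Moreover, every $L^2$-solution $\dot\phi$ of $P\dot\phi=-\dot A\phi$ is tangent to a family of kernel elements of minimising operators.

We claim that the currents of $\phi$ may be assumed independent at $x$. This is automatic for $n=3$. For $n>3$ it suffices to show that the values $\dot\phi(x)$ span $\Sigma^0_x$. Suppose that $c\neq0$ is orthogonal to all of them. In particular $c$ is orthogonal to the values of $K^0$, so $PG=c\,\delta_x$ has a solution that is square-integrable at infinity. For $\dot A$ supported away from $x$,
\[
0=(\dot\phi(x),c)=-\textstyle\int(\dot A\phi,G).
\]
By Lemma \ref{lem:split}, $G\in\cJ\phi$ on a punctured neighbourhood of $x$. However, the leading singularity of $G$ in the direction $v$ is a non-zero multiple of $(b^{-1}v)c$. These spinors span a space of dimension $n>3\geq r$, a contradiction. The claim follows.

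Lemma \ref{lem:coker} now gives $K^1=\cJ\phi$. Thus $R\phi=J\phi$ for some $J\in\cJ$. Since $JR$ is skew, $R\phi\perp J\phi$, and so $R\phi=0$. Therefore $R$ vanishes on $K^1=\cJ\phi$, and by symmetry also on $K^0$. The required metric is $g_b$.
\end{proof}

On the solid torus, completed by a cylindrical end, we use a metric of the form $(\R^2\times\R^{n-2})/\Z^{n-2}$. Here $\R^2$ is rotationally symmetric, non-negatively curved and cylindrical at infinity, and $\Z^{n-2}$ acts by translations of $\R^{n-2}$ combined with rotations of $\R^2$. These can be chosen to induce the given metric on $\T$. By the Lichnerowicz formula, the $L^2$-kernel of $D$ on this piece is zero.

\subsection{Prescribed eigenvalues}
We recall some facts from \cite{ABS,LM}. Let $\bS$ be the complex spinor module. The usual Dirac operator is obtained from the $\Cl$-linear one by applying $\otimes_{\Cl}\bS$. Define
\[
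h_0(M)=\begin{cases}|\hat A(M)|&n\equiv0\bmod4,\\ 1&n\equiv1\bmod8,\ \alpha(M)\neq0,\\ 2&n\equiv2\bmod8,\ \alpha(M)\neq0,\\ 0&\text{otherwise,}\end{cases}
\qquad
m=\begin{cases}2&n\equiv2,3,4\bmod8,\\ 1&\text{otherwise.}\end{cases}
\]
Put $\nu=m$ if $n\equiv3\bmod4$, and $\nu=2m$ otherwise. For every metric, all complex multiplicities are divisible by $m$, the spectrum is symmetric unless $n\equiv3\bmod4$, and $\dim_\C\ker D\in h_0+\nu\Z_{\geq0}$ by the index theorem. If the $\Cl$-linear kernel is rigid, then $\dim_\C\ker D=h_0$.

Let $\cE$ be the restriction to $\Cl$ of an irreducible graded module over the Clifford algebra of $\R^{n+1}$. The extra generator, composed with the grading, is an involution $\sigma\in\cH(\cE)$. We have $\dim_\C\cE\otimes_{\Cl}\bS=\nu$. If $n\equiv3\bmod4$, we may take for $\sigma$ the central volume element that acts as $+1$ on $\bS$. Otherwise $\bS$ has a real-linear automorphism anticommuting with vectors, so $\sigma$ has the eigenvalues $\pm1$ on $\cE\otimes_{\Cl}\bS$, each with multiplicity $m$. Finally, left multiplication by $e_1e_2e_3$ is an involution in $\cH(\Cl)$, so $\Cl$ is a sum of copies of $\cE$.

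\begin{thm}\label{thm:spec}
Let $M^n$ be a closed connected spin manifold, $n\geq3$. Let $\Lambda>0$ and $\lambda_1,\dots,\lambda_j\in(-\Lambda,\Lambda)$, where $j\geq0$ and both zeros and repetitions are allowed. There is a metric on $M$ whose Dirac spectrum in $(-\Lambda,\Lambda)$, with complex multiplicities, consists of $h_0(M)$ zeros together with
\begin{enumerate}
\item $m$ copies of the list $\lambda_1,\dots,\lambda_j$, if $n\equiv3\bmod4$;
\item $m$ copies of the list $\lambda_1,-\lambda_1,\dots,\lambda_j,-\lambda_j$, otherwise.
\end{enumerate}
\end{thm}
\begin{proof}
Take $\cK_0$ from Lemma \ref{lem:rigid}, and let $c$ be the dimension of the space of odd $\Cl$-linear maps $\cK_0\to\cE$. Choose $k$ in Proposition \ref{prop:model} so large that $\cK_Y=\cE\otimes\R^\ell$ with $\ell>j+c$. For $t\in\cH=\cH(\cK_Y)$, choose a compactly supported potential $A_t$ on $Y$, linear in $t$, that compresses to $t$. Let $\mathbb B\subset\cH$ be the closed ball of radius $\Lambda+2$ in the operator norm.

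We first reduce the problem to finite dimensions. Join $X$, $Y$ and the solid torus by necks of length $L$, beyond the supports of all potentials. This gives $M$ with an operator $P_L=D+A$. Take cut-off functions $\chi_1,\chi_2,\chi_3$ for the three pieces, with $\sum\chi_i^2=1$ and $|d\chi_i|=O(1/L)$. Let $\pi_L$ be the orthogonal projection onto $\cK_L=\chi_1\cK_0\oplus\chi_2\cK_Y$. Then $\|P_L\pi_L\|\to0$ in $L^2$ as $L\to\infty$, and polar decomposition identifies $\cK_L$ isometrically with $\cK_0\oplus\cK_Y$.

If $\psi\perp\cK_L$, each $\chi_i\psi$ is orthogonal to the kernel on its own piece. The identity
\[
\textstyle\sum\|P_L(\chi_i\psi)\|^2=\|P_L\psi\|^2+\sum\|d\chi_i\cdot\psi\|^2
\]
therefore bounds $\|P_L\psi\|/\|\psi\|$ from below, uniformly for large $L$. So $(1-\pi_L)P_L(1-\pi_L)$ has kernel $\cK_L$ and no other spectrum in a fixed interval $(-2a,2a)$. It differs from $P_L$ by a bounded operator whose norm tends to zero.

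Now apply first-order perturbation theory to $P_L+\delta A_t$, for $t\in\mathbb B$. The polar part of its spectral projection for $(-a,a)$ identifies $\cK_L$ with the corresponding spectral subspace, as a graded module. On this subspace the operator becomes
\begin{equation}\label{eq:red}
\delta\,(0\oplus t)+O(\delta^2)+o(1),
\end{equation}
where $O(\delta^2)$ is uniform in $L$ and $o(1)$ refers to $L\to\infty$. Fix $\delta$ small, and then $L$ large.

Approximate $P_L+\delta A_t$ by $Q_t=U_t^*D_{b_t}U_t$, using Theorem \ref{thm:approx}. Since
\[
(D_{b_t}-z)^{-1}=U_t(Q_t-zU_t^*U_t)^{-1}U_t^*,
\]
the resolvents on the circle $|z|=a$ converge in norm, uniformly in $t$. Hence \eqref{eq:red} holds for $D_{b_t}$ too, up to an arbitrarily small error. Multiply the metrics by $\delta^2$. We obtain a continuous family of metrics whose $\Cl$-linear Dirac spectrum in $(-\Lambda,\Lambda)$ is that of a continuous family
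\[
R(t)=\begin{bmatrix}0&\beta(t)^*\\ \beta(t)&\tau(t)\end{bmatrix}\in\cH(\cK_0\oplus\cK_Y),\qquad\|R(t)-0\oplus t\|<\tfrac12,\quad t\in\mathbb B .
\]
The upper left entry vanishes because $\cK_0$ is rigid.

It remains to choose $t$. Let $\cF$ be the manifold of symmetric $\ell\times\ell$ matrices $T$ with eigenvalues $\lambda_1,\dots,\lambda_j$ and $\Lambda+1$, the last with multiplicity $\ell-j$. Let $\mathcal V\to\cF$ be the rank $j$ bundle whose fibre is the sum of the eigenspaces for the $\lambda_i$. The map
\[
(T,t)\longmapsto\big(\tau(t)-\sigma\otimes T,\ \pr_{\cE\otimes\mathcal V_T}\beta(t)\big)
\]
is a continuous section of $\cH\oplus\mathcal V^{\oplus c}$ over $\cF\times\mathbb B$. On $\cF\times\partial\mathbb B$ it is linearly homotopic to $(t,0)$ through sections without zeros. Its relative Euler class mod $2$ is thus the product of $w_j(\mathcal V)^c$ with the generator of $H^*(\mathbb B,\partial\mathbb B;\Z_2)$.

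The class $w_j^c$ is non-zero on the Grassmannian of $j$-planes in $\R^\ell$, since $c\leq\ell-j$. The manifold $\cF$ is a flag bundle over this Grassmannian, so the pull-back is non-zero by the Leray--Hirsch theorem. Hence the section has a zero $(T,t)$.

At this point $R(t)$ preserves $\cE\otimes\mathcal V_T$ and acts on it as $\sigma\otimes T$. This produces the lists in (1) and (2). On the complement $\cK_0\oplus(\cE\otimes\mathcal V_T^\perp)$, the operator $R(t)$ is within $\frac12$ of $0\oplus(\Lambda+1)\sigma$. Its eigenvalues there have modulus greater than $\Lambda$, except on a spectral subspace isomorphic to $\cK_0$. On that subspace $R(t)$ vanishes, by rigidity.

The case $j=0$, with the same $\cK_0$, gives a metric whose $\Cl$-linear kernel is $\cK_0$. Therefore $\dim_\C\cK_0\otimes_{\Cl}\bS=h_0(M)$, and the proof is complete.
\end{proof}

\begin{cor}
On a closed connected spin manifold of dimension $n\geq3$, the values taken by $\dim_\C\ker D^g$ are exactly
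\[
h_0(M),\quad h_0(M)+\nu,\quad h_0(M)+2\nu,\quad\dots,
\]
where $\nu=2,2,4,2,4,2,2,1$ for $n\equiv0,1,\dots,7\bmod8$, respectively. In particular, the dimension of the space of harmonic spinors is unbounded.
\end{cor}

\end{document}
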